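\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{lemmaA}{Lemma A}
\theoremstyle{definition}
\newtheorem*{definition*}{\sc Definition}
\newtheorem{example}{\bf Example}
\newtheorem{remark}{\bf Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Fractional Brownian motion with critical and measure-valued drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove weak existence and uniqueness in law for $dX=-b(X)dt+dB^H$, $0<H<\frac12$, from every point of $\R^d$, for a scaling-critical class of drifts that contains small Morrey and Hardy-type vector fields. At the critical scaling, uniqueness holds among solutions that obey a bound on the variation of their drift. The class also contains $L^p$ for $\frac dp<\frac1H-1$ and finite measures for $H<\frac1{d+1}$, and there finite variation suffices. In particular, skew fractional Brownian motion is strongly well posed for every $H<\frac12$.
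\end{abstract}

\maketitle

Throughout, $d\geq1$, $0<H<\frac12$ and
$$
\alpha:=\frac1H-1>1 .
$$
We write $B_r(x)$ for an open ball, $|b|$ for the total variation of a vector measure $b$, and $[\varphi]_{s,t}$ for the variation of a path $\varphi$ on $[s,t]$. Locally integrable functions are also regarded as measures. The operator $P_t$ is convolution with the centred Gaussian density of covariance $t^{2H}I$. Given a filtration $(\F_t)$, put $\E_t:=\E[\,\cdot\mid\F_t]$.

\medskip

\textbf{1.~}Let $B^H$ be a $d$-dimensional fractional Brownian motion with Hurst index $H$. We study the equation
\begin{equation}
\label{sde}
X(t)=x-\int_0^t b(X(s))ds+B^H(t),\qquad t\geq0,\quad x\in\R^d .
\end{equation}
The scaling that preserves the noise replaces $b$ by $R^\alpha b(R\,\cdot)$, so singularities of order $\alpha$ are critical.

Bounded drifts on the line were treated in \cite{NO}. Strong well-posedness holds for $b$ in the Besov space $B^a_{\infty,\infty}$ with $a>1-\frac1{2H}$ \cite{CG}; see also \cite{L,GG}. Weak \emph{existence} is known in the whole subcritical range. By \cite{BLMy} it holds for $b\in L^p$ if $\frac dp<\alpha$ and for finite measures if $H<\frac1{d+1}$, and it may fail if $\frac dp>\alpha$.

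Less is known about \emph{uniqueness}. In \cite{BM} it is proved, in law, for $a>\frac12-\frac1{2H}$. For finite measures this means $H<\frac1{2d+1}$. For $d=1$ and $b$ a point mass (skew fractional Brownian motion) it gives $H<\frac13$, improving on \cite{ART,BLMy}. Very recently, \cite{BLMa} established strong well-posedness for a class of drifts in $L^q_tL^p_x$. For the solutions constructed there, $X-x-B^H$ lies in $W_2^{H+\frac12+\epsilon}$, and so in the Cameron--Martin space. Such regularity is not expected for a point mass when $H>\frac13$.

To our knowledge, uniqueness for measures in the full range $H<\frac1{d+1}$ has remained open, and so has the solvability of \eqref{sde} for drifts of critical order. For Markov noises, critical drifts are accessible through the resolvent; see \cite{Ki,KS} and, for stable noise, \cite{KY}. We treat such drifts for \eqref{sde}, where no resolvent is available.

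\begin{definition*}
Let $0\leq\beta<\frac\alpha2$ and $\delta>0$. An $\R^d$-valued Radon measure $b$ is in the class $\mathbf M^\beta_\delta$ if, for some $R_0>0$,
\begin{equation}
\label{class}
\biggl(R^{-d}\int_{B_R(x)}\Bigl(\frac{|b|(B_r(z))}{r^d}\Bigr)^2dz\biggr)^{\frac12}\leq\delta R^{-\alpha}\Bigl(\frac Rr\Bigr)^\beta,\qquad 0<r\leq R\leq R_0,\quad x\in\R^d .
\end{equation}
\end{definition*}

This class is invariant under the above scaling. To describe two subclasses, put $m_r(z):=r^{-d}|b|(B_r(z))$.

\emph{Subcritical measures.} Suppose that for some $0\leq\alpha'<\alpha$
\begin{equation}
\label{sub}
|b|(B_r(z))\leq C r^{d-\alpha'},\qquad 0<r\leq1,\quad z\in\R^d .
\end{equation}
From $m_r^2\leq Cr^{-\alpha'}m_r$ we get \eqref{class} with $\beta=\frac{\alpha'}2$ and $\delta=C'R_0^{\alpha-\alpha'}$. Thus $b\in\mathbf M^{\alpha'/2}_\delta$ for \emph{every} $\delta>0$. This covers $L^p$ with $\frac dp<\alpha$, and finite measures with $H<\frac1{d+1}$.

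\emph{Critical Morrey fields.} Suppose that $\bigl(R^{-d}\int_{B_R(x)}|b|^p\bigr)^{1/p}\leq\delta R^{-\alpha}$ for $R\leq R_0$, $x\in\R^d$, where $1<p\leq2$. From $m_r^2\leq(C\delta r^{-\alpha})^{2-p}m_r^p$ we get $b\in\mathbf M^\beta_{C\delta}$ with $\beta=\alpha(1-\frac p2)$. When $\alpha<d$, this covers all of $L^{d/\alpha}$, as well as the fields of small norm in weak $L^{d/\alpha}$.

\medskip

\textbf{2.\;}We work on a filtered probability space satisfying the usual conditions. It carries a two-sided Brownian motion $W$ whose increments before $t\geq0$ are $\F_t$-measurable and whose increments after $t$ are independent of $\F_t$. The noise is
$$
B^H(t):=\int_{-\infty}^t\bigl(k(t-s)-k(-s)\bigr)dW(s),\qquad k(t):=\sqrt{2H}\,t^{H-\frac12}\mathbf 1_{t>0}.
$$
(Another normalization of $B^H$ only rescales $b$.)

A continuous adapted process $X$ is a \emph{weak solution} of \eqref{sde} if its drift part $\varphi:=X-x-B^H$ has the following form. When $b$ is a Borel function, $\int_0^t|b(X(s))|ds<\infty$ and $\varphi(t)=-\int_0^tb(X(s))ds$ a.s. When $b$ is a measure,
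\begin{equation}
\label{reg}
\varphi(t)=-\lim_{\sigma\downarrow0}\int_0^tP_\sigma b(X(s))ds\quad\text{in probability, locally uniformly in }t .
\end{equation}
The solution is \emph{$\kappa$-admissible} if, for some $t_0>0$,
\begin{equation}
\label{adm}
\E_s[\varphi]_{s,t}\leq\kappa(t-s)^H,\qquad 0\leq s<t\leq s+t_0 .
\end{equation}
For admissible solutions and $b$ a function, the two definitions agree (Lemma \ref{occ}).

\begin{theorem}[Main result]
\label{main}
Let $d\geq1$, $0<H<\frac12$, $0\leq\beta<\frac\alpha2$. There are $\kappa,\delta>0$, depending only on $d,H,\beta$, such that for all $b\in\mathbf M^\beta_\delta$ and $x\in\R^d$:

\smallskip

{\rm(\textit{i})} Equation \eqref{sde} has a $\kappa$-admissible weak solution.

\smallskip

{\rm(\textit{ii})} All $\kappa$-admissible weak solutions have the same law. This law is the weak limit, in $C([0,\infty[,\R^d)$, of the solutions with drifts $b^n$, whenever the $b^n$ are bounded and Lipschitz, satisfy \eqref{class} with the same $\beta,\delta,R_0$, and converge to $b$ as distributions.

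\smallskip

{\rm(\textit{iii})} If $b$ satisfies \eqref{sub}, then every weak solution whose drift part has locally finite variation is $\kappa$-admissible.

\smallskip

{\rm(\textit{iv})} If $d=1$, then a $\kappa$-admissible solution is adapted to the completed filtration of $B^H$, and two such solutions driven by the same $B^H$ coincide.
\end{theorem}

So under \eqref{sub} no smallness is required. If moreover $b$ is a function, uniqueness in law holds among all weak solutions.

\begin{remark}
Weak solutions are often defined through the Volterra representation of $B^H$ on $[0,\infty[$. Such a solution is also one in our sense. Indeed, $\F_t$ is then conditionally independent of $B^H$ given $B^H|_{[0,t]}$. Sample $B^H|_{]-\infty,0]}$ from its conditional law given $B^H|_{[0,\infty[}$, using independent randomness, and adjoin it to $\F_0$. The conditional independence persists for the two-sided process. Hence the increments of $W$ after $t$ are independent of the enlarged $\F_t$.
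\end{remark}

\begin{example}
1) Let $d=1$ and let $b=c\,\delta_0$ be a point mass, $c\in\R$. Then \eqref{sub} holds with $\alpha'=1<\alpha$. By \eqref{reg}, the drift part of any solution is monotone. Hence, \emph{for every $H<\frac12$, skew fractional Brownian motion exists as a strong solution and is pathwise unique}. The same is true for every finite measure of one sign.

2) Let $H>\frac1{d+1}$ and $b(x)=c|x|^{-1/H}x$. This field is of exactly critical order, and it satisfies the Morrey condition for $1<p<\frac d\alpha$. For small $|c|$, equation \eqref{sde} has a unique in law admissible solution from every point. The solution started at the singularity is self-similar with index $H$, by uniqueness.
\end{example}

\begin{remark}
In \cite{KS} the drift is never squared. The gradient of the free kernel is bounded pointwise, and $|b|$ is cut into two factors, each of which absorbs a part of the smoothing. The smallness of $\delta$ is then exchanged for regularity that holds at every starting point, uniformly along approximations of $b$. The Cauchy--Schwarz step in Lemma \ref{split} below loosely resembles this splitting: one factor is measured in space, the other in time along the trajectory. Lemma \ref{holder} is analogous to the Feller property.

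Other ingredients also have precedents. It\^o's formula along conditional means appears in \cite{VZ}, and the same conditioning underlies \cite{L}. Self-improving bounds of the type \eqref{adm} are used by Krylov \cite{Kr}. Lemma \ref{corr} is a form of the It\^o--Tanaka trick \cite{FGP}. Paying for a displacement by a shift of the noise is the idea of the couplings in \cite{H,BM}. The passage from weak to strong uniqueness on the line is classical; cf.\,\cite{BM}.
\end{remark}

\begin{remark}
The analogue $|b|\leq\delta(\lambda-\Delta)^{\alpha/2}$ of the weak form-boundedness condition of \cite{KS} yields \eqref{class} with $\beta=\frac\alpha2$, up to a constant. We do not cover this endpoint. For critical drifts we make no claim about solutions that violate \eqref{adm}. For $d\geq2$ we do not claim pathwise uniqueness; see \cite{HR} for examples of its failure with other irregular drifts.
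\end{remark}

\section{Preliminaries}

By scaling, we may take $R_0=t_0=1$. Increasing $\beta$ weakens \eqref{class}, so we may write
$$
\beta=\frac\alpha2-\eta,\qquad 0<\eta\leq\frac12 .
$$
We always assume $\kappa\leq\frac18$. Constants $C$ depend only on $d,H,\beta$, and on the time horizon $T\in\mathbb N$ once it has been introduced. In particular, they do not depend on $\kappa$. When $\ell$ and $\rho$ appear together, $\rho=\ell^H$, that is, $\ell=\rho^{1+\alpha}$. The symbol $\sum_\ell$ denotes the sum over $\ell=1,\frac12,\frac14,\dots$

Let $\M_\delta$ be the set of nonnegative measures satisfying \eqref{class} with $R_0=1$. A measure dominated by an element of $\M_\delta$ is in $\M_\delta$. By Minkowski's inequality, convolution with $g\geq0$ maps $\M_\delta$ into $\M_{\delta\|g\|_1}$. Put
$$
\Gamma_\rho(x):=\rho^{-d}e^{-|x|/\rho},\qquad \mu_\rho:=\Gamma_\rho*\mu .
$$
Then
\begin{equation}
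\label{loglip}
\mu_\rho(x+z)\leq e^{|z|/\rho}\mu_\rho(x),\qquad\text{and hence}\qquad \mu_\rho^2\leq C\,\Gamma_\rho*\mu_\rho^2 .
\end{equation}
The function $\Gamma_\rho$ is dominated by a sum $\sum_nc_n\rho^{-d}\mathbf 1_{B_\rho(z_n)}$ with $\sum_nc_n\leq C$. Therefore, for $\mu\in\M_\delta$ and $0<\rho\leq R\leq1$,
\begin{equation}
\label{mu}
\Gamma_R*\mu_\rho^2\leq C\delta^2R^{-2\alpha}\Bigl(\frac R\rho\Bigr)^{\alpha-2\eta},\qquad \mu_\rho\leq C\delta\rho^{-\alpha}.
\end{equation}
Gaussian densities are dominated by exponential ones, which gives the pointwise bound
\begin{equation}
\label{ptw}
|P_tf|+\rho|\nabla P_tf|\leq C\mu_\rho\qquad\text{if }|f|\leq\mu,\quad \tfrac\ell2\leq t\leq\ell .
\end{equation}

Fix $\gamma\in C_c^\infty(B_1(0))$ with $\int\gamma=1$ and with vanishing moments of orders $1,\dots,m-1$, where $m\geq\alpha+2$. For a vector measure $c$ and $0<\eps\leq1$, set $c^{(\eps)}:=\gamma_\eps*c$, where $\gamma_\eps:=\eps^{-d}\gamma(\cdot/\eps)$.

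\medskip

We shall consider processes of the form
\begin{equation}
\label{proc}
X(t)=y(t)+\int_0^tk(t-s)dW(s)+\varphi(t).
\end{equation}
Here $y$ is an arbitrary $\F_0$-measurable c\`adl\`ag path, and $\varphi$ is continuous, adapted, of locally finite variation, with $\varphi(0)=0$. We call $X$ \emph{admissible} if \eqref{adm} holds with $t_0=1$. Solutions of \eqref{sde} of finite variation have this form, with $y-x$ the contribution of $W|_{]-\infty,0]}$ to $B^H$. The \emph{state} of $X$ at time $t$ is the path
$$
Y_t(r):=y(r)+\int_0^{t\wedge r}k(r-s)dW(s)+\varphi(t\wedge r),\qquad r\geq0 .
$$
Thus $Y_t(r)=X(r)$ for $r\leq t$. The process $X(a+\cdot)$ is again of the form \eqref{proc}, with $y$ replaced by $Y_a(a+\cdot)$. So an estimate on $[0,1]$ under $\E_0$ transfers to $[a,a+1]$ under $\E_a$.

For admissible $X$ and $t-s\leq1$ we have Khasminskii's inequality
\begin{equation}
\label{kh}
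\E_s[\varphi]_{s,t}^n\leq n!\,\bigl(\kappa(t-s)^H\bigr)^{n-1}\,\E_s[\varphi]_{s,t},\qquad n\geq1 .
\end{equation}
It follows by induction from $[\varphi]_{s,t}^n=n\int_s^t[\varphi]_{a,t}^{n-1}|d\varphi(a)|$.

For fixed $r$, the process $t\mapsto Y_t(r)$ is a semimartingale on $[0,r]$, and $\partial_tP_t=\frac12k(t)^2\Delta P_t$. So, for $f$ bounded and Lipschitz and $t\leq r$, It\^o's formula reads
\begin{equation}
\label{ito}
P_{r-t}f(Y_t(r))=P_rf(y(r))+\int_0^t\nabla P_{r-s}f(Y_s(r))\cdot\bigl(k(r-s)dW(s)+d\varphi(s)\bigr).
\end{equation}
If $\E[\varphi]_{0,\tau}<\infty$, we obtain
\begin{equation}
\label{duh}
\E_0\int_0^\tau f(X(r))dr=\int_0^\tau P_rf(y(r))dr+\E_0\int_0^\tau\!\!\int_0^r\nabla P_{r-s}f(Y_s(r))\cdot d\varphi(s)\,dr .
\end{equation}
Since $|\nabla P_tf|\leq Ct^{-H}\|f\|_\infty$, a monotone class argument extends \eqref{duh} to all bounded Borel $f$.

Finally, we need the following estimate, whose proof is given in the appendix.

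\begin{lemmaA}
Let $\kappa$ be small enough, depending on $d$ and $\eta$. Let $X$ be admissible, $\mu\in\M_\delta$ with any $\delta>0$, and $0<\ell\leq1$. Put
$$
S_\ell(r):=\sup_{(r-\ell)_+\leq t\leq r}\mu_\rho(Y_t(r)).
$$
Then
\begin{equation}
\label{E}
\tag{$E$}
\E_0\int_0^1S_\ell(r)^2dr\leq C\delta^2\rho^{\eta-\alpha}.
\end{equation}
\end{lemmaA}

\section{Proof of Theorem \ref{main}}

From now on $\kappa$ is as small as Lemma A requires. It will be decreased once more, in Lemma \ref{holder}.

\begin{lemma}
\label{split}
Let $X$ be admissible, $\mu\in\M_\delta$, $0<\ell\leq1$. Then
$$
J_\ell(\mu):=\E_0\int_0^1\!\!\int_{(r-\ell)_+}^r\mu_\rho(Y_s(r))\,|d\varphi(s)|\,dr\leq C\delta\rho^{1+\frac\eta2}.
$$
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality,
\begin{align*}
J_\ell(\mu)&\leq\Bigl(\E_0\int_0^1S_\ell(r)^2dr\Bigr)^{\frac12}\Bigl(\int_0^1\E_0[\varphi]^2_{(r-\ell)_+,r}\,dr\Bigr)^{\frac12}\\
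&\text{(by \eqref{E}, and by \eqref{kh} with $n=2$)}\\
&\leq C\delta\rho^{\frac{\eta-\alpha}2}\bigl(2\kappa\rho\cdot\ell\,\E_0[\varphi]_{0,1}\bigr)^{\frac12}\leq C\delta\rho^{\frac{\eta-\alpha}2}\rho^{1+\frac\alpha2}.\qedhere
\end{align*}
\end{proof}

\begin{lemma}
\label{occ}
There is $C_0=C_0(d,H,\beta)\geq1$ with the following properties.

$(\mathbf a)$ If $X$ is admissible and $f\geq0$ is a Borel function in $\M_\delta$, then
$$
\E_s\int_s^tf(X(r))dr\leq C_0\delta(t-s)^H,\qquad 0<t-s\leq1 .
$$

$(\mathbf b)$ If $X$ is admissible and $b$ is a Borel vector field with $|b|\in\M_\delta$, then $\E\int_0^T|P_\sigma b-b|(X(r))dr\to0$ as $\sigma\downarrow0$.

$(\mathbf c)$ Let $c$ be bounded and Lipschitz, with $|c|\in\M_\delta$ and $2C_0\delta\leq\kappa$. Then, for every $y$, the solution of \eqref{proc} with $\varphi=-\int_0^\cdot c(X(r))dr$ is admissible.
\end{lemma}

\begin{proof}
$(\mathbf a)$ Shifting and rescaling, we may take $[s,t]=[0,1]$. Note that this uses \eqref{adm} only inside $[s,t]$. Apply \eqref{duh} to $f\wedge n$, split the last integral according to the dyadic size of $r-s$, use \eqref{ptw}, and let $n\to\infty$. We get
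\begin{equation}
\label{series}
\E_0\int_0^1f(X(r))dr\leq\int_0^1P_rf(y(r))dr+C\sum_\ell\rho^{-1}J_\ell(f).
\end{equation}
By \eqref{mu} and \eqref{ptw}, $P_rf\leq C\delta r^{H-1}$. By Lemma \ref{split}, the terms of the series are at most $C\delta\rho^{\eta/2}$.

$(\mathbf b)$ Use \eqref{series} on each unit interval with $f=|P_\sigma b-b|\in\M_{2\delta}$. As $\sigma\downarrow0$, $f\to0$ in $L^1_{\rm loc}$. So, for fixed $\rho$ and $r$, the functions $\Gamma_\rho*f$ and $P_rf$ tend to $0$ pointwise and boundedly. The majorants found in $(\mathbf a)$ allow us to pass to the limit.

$(\mathbf c)$ Since $[\varphi]_{s,t}\leq\|c\|_\infty(t-s)$, the bound \eqref{adm} holds with some $t_0>0$. Suppose that it holds with a given $t_0\leq1$. By $(\mathbf a)$ applied to $f=|c|$, it then holds with $C_0\delta$ in place of $\kappa$. Cutting an interval into two halves, we obtain it with $2t_0$ and the constant $2C_0\delta\leq\kappa$. Finitely many doublings give the claim.
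\end{proof}

We call a vector field \emph{regular} if it satisfies the assumptions of Lemma \ref{occ}$(\mathbf c)$. Fix $T\in\mathbb N$. For a c\`adl\`ag path $V$, let $[V]$ be $|V(0)|$ plus the variation of $V$ on $[0,T[$.

\begin{lemma}
\label{corr}
Let $X$ be admissible, $c$ regular, $0<\eps\leq1$. Then
$$
\int_0^t(c-c^{(\eps)})(X(r))dr=M(t)+A(t)-u(t),\qquad 0\leq t<T,
$$
where $M$ is a continuous martingale with $M(0)=0$, the processes $A$ and $u$ are adapted and c\`adl\`ag, and
$$
|u|\leq C\eps,\quad \E\int_0^T|u|^2dt\leq C\eps^{2+\alpha+\eta},\quad \E|M(T)|^2\leq C\eps^{1+\eta},\quad \E[A]\leq C\eps^{\frac\eta2}.
$$
In particular,
\begin{equation}
\label{sup}
\E\sup_{t\leq T}\Bigl|\int_0^t(c-c^{(\eps)})(X(r))dr\Bigr|\leq C\eps^{\frac\eta2}.
\end{equation}
\end{lemma}

\begin{proof}
First let $T=1$. Put $f:=c-c^{(\eps)}$ and $u(t):=\int_t^1P_{r-t}f(Y_t(r))dr$. Integrate \eqref{ito}, with $t\wedge r$ in place of $t$, over $r\in[0,1]$. By the stochastic Fubini theorem we get the required identity, with $M=\int_0^\cdot h\,dW$ and
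\begin{gather*}
h(s):=\int_s^1k(r-s)\nabla P_{r-s}f(Y_s(r))dr,\\
A(t):=u(0)+\int_0^t\Bigl(\int_s^1\nabla P_{r-s}f(Y_s(r))dr\Bigr)d\varphi(s).
\end{gather*}
Let $\mu:=|c|+|\gamma_\eps|*|c|\in\M_C$ and $\omega(\rho):=1\wedge(\eps/\rho)^m$. We claim that
$$
|P_tf|+\rho|\nabla P_tf|\leq C\omega(\rho)\mu_\rho,\qquad \tfrac\ell2\leq t\leq\ell .
$$
For $\rho\leq\eps$ this is \eqref{ptw}. For $\rho>\eps$, write $P_tf=(p-\gamma_\eps*p)*c$, where $p$ is the kernel of $P_t$. Taylor's formula and the vanishing moments of $\gamma$ give $|\nabla^j(p-\gamma_\eps*p)|\leq C(\eps/\rho)^m\rho^{-j}\Gamma_\rho$ for $j=0,1$, and the claim follows.

Note that $\sum_\ell\omega(\rho)\rho^a\leq C_a\eps^a$ for $0<a<m$, and that $k(t)\leq C\rho\ell^{-1/2}$ for $t\geq\frac\ell2$. By \eqref{mu},
$$
|u|\leq C\sum_\ell\omega(\rho)\,\ell\rho^{-\alpha}\leq C\eps .
$$
Put $\Sigma_\ell(t):=\int_t^{(t+\ell)\wedge1}S_\ell(r)dr$. Then
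$$
|u|\leq C\sum_\ell\omega(\rho)\Sigma_\ell,\qquad |h|\leq C\sum_\ell\omega(\rho)\ell^{-\frac12}\Sigma_\ell .
$$
Let $\|\cdot\|$ be the norm in $L^2(dt\otimes\mathbb P)$. By Minkowski's inequality and \eqref{E}, $\|\Sigma_\ell\|\leq C\ell\rho^{(\eta-\alpha)/2}$. Hence
$$
\|u\|\leq C\sum_\ell\omega(\rho)\rho^{1+\frac{\alpha+\eta}2}\leq C\eps^{1+\frac{\alpha+\eta}2},\qquad
\|h\|\leq C\sum_\ell\omega(\rho)\rho^{\frac{1+\eta}2}\leq C\eps^{\frac{1+\eta}2}.
$$
By Lemma \ref{split}, $\E[A]\leq C\eps+C\sum_\ell\omega(\rho)\rho^{-1}\E J_\ell(\mu)\leq C\eps^{\eta/2}$.

For general $T$, repeat the construction on each $[n,n+1[$. Since $u$ tends to $0$ at the right end of each of these intervals, the pieces fit together, with $A$ acquiring a jump $u(n)$ at time $n$. Finally, \eqref{sup} follows from Doob's inequality.
\end{proof}

Next we estimate how the law of a solution responds to a displacement. A \emph{test functional} is a function $\Phi$ of a c\`adl\`ag path such that
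$$
|\Phi|\leq1,\qquad |\Phi(y)-\Phi(y')|\leq\int_0^T|y(r)-y'(r)|dr .
$$
Fix $\Phi$ and a regular $c$. Given $s\geq0$ and a deterministic c\`adl\`ag path $y$, let $X^{s,y}$ be equal to $y$ on $[0,s[$ and solve
$$
X(r)=y(r)+\int_s^rk(r-a)dW(a)-\int_s^rc(X(a))da,\qquad r\geq s .
$$
Put $U_s(y):=\E\Phi(X^{s,y})$. If $Y_t$ is the state of $X^{s,y}$ at time $t\geq s$, then $U_t(Y_t)=\E_t\Phi(X^{s,y})$. Also,
\begin{equation}
\label{past}
|U_s(y)-U_s(y')|\leq\int_0^T|y-y'|dr\qquad\text{if }y=y'\text{ on }[s,\infty[ .
\end{equation}
Define $\theta\in\,]0,1[$ by
\begin{equation}
\label{theta}
\frac{\theta\eta}2-(1+\alpha)(1-\theta)=\frac\eta4 .
\end{equation}

\begin{lemma}
\label{holder}
Let $\kappa$ be small enough, depending only on $d,H,\beta$. Then, for all regular $c$, all test functionals and all $s,y$,
$$
\bigl|U_s(y+z\mathbf 1_{[s,\infty[})-U_s(y)\bigr|\leq C|z|^\theta,\qquad z\in\R^d .
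$$
\end{lemma}

\begin{proof}
We use a class of displacements that also contains those produced by the noise. Let $\mathcal G(s,R)$ consist of the c\`adl\`ag paths $g$ that are $C^1$ on $]s+R,\infty[$ and satisfy
$$
\sup|g|\leq R^H,\qquad |g'(r)|\leq\frac{R^H}{r-s}\quad(r>s+R).
$$
Let $K$ be the supremum of $R^{-H\theta}|U_s(y+g)-U_s(y)|$ over all $s$, $y$, $R>0$ and $g\in\mathcal G(s,R)$. Since $|U_s|\leq1$ and $c$ is Lipschitz, Gronwall's inequality shows that $K<\infty$. As $z\mathbf 1_{[s,\infty[}\in\mathcal G(s,|z|^{1/H})$, it is enough to prove that $K\leq C$. Cutting $g$ into equal parts, we see that
\begin{equation}
\label{mult}
|U_s(y+g)-U_s(y)|\leq(1+\Lambda)KR^{H\theta}\qquad\text{for }g\in\Lambda\,\mathcal G(s,R),\ \Lambda\geq0 .
\end{equation}

Let $L\geq4$, $g\in\mathcal G(s,R)$, $\ell:=LR$. If $\ell>1$, then $|U_s(y+g)-U_s(y)|\leq2L^{H\theta}R^{H\theta}$. So let $\ell\leq1$. Fix a smooth $\chi:\R\to[0,1]$ that equals $0$ on $]-\infty,\frac12]$ and $1$ on $[1,\infty[$. Put
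$$
g_2(r):=\chi\Bigl(\frac{r-s}\ell\Bigr)g(r),\qquad g_1:=g-g_2 .
$$
In the next two steps the path $y$ is arbitrary.

\smallskip

$(\mathbf a)$ $\;|U_s(y+g_1)-U_s(y)|\leq TR^H+K(2\kappa L^H)^\theta R^{H\theta}$.

Run $X^{s,y}$ and $X^{s,y+g_1}$ with the same $W$. Let $\varphi,\varphi'$ be their drift parts, set to $0$ before $s$, and let $Y,Y'$ be their states at time $t:=s+\ell$. Then
$$
Y'-Y=g_1+(\varphi'-\varphi)(\cdot\wedge t).
$$
The first term vanishes on $[t,\infty[$, so \eqref{past} applies to it. The second term belongs to $\mathcal G(t,D^{1/H})$, where $D:=[\varphi]_{s,t}+[\varphi']_{s,t}$. Hence
$$
|U_s(y+g_1)-U_s(y)|\leq\E|U_t(Y')-U_t(Y)|\leq TR^H+K\,\E D^\theta .
$$
By Lemma \ref{occ}$(\mathbf c)$, $\E D\leq2\kappa\ell^H$. Jensen's inequality gives $(\mathbf a)$.

\smallskip

$(\mathbf b)$ $\;|U_s(y+g_2)-U_s(y)|\leq C_1(K+1)L^{-H(1-\theta)}R^{H\theta}$, where $C_1=C_1(d,H,\theta)$.

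The path $g_2$ is $C^1$, vanishes on $[0,s+\frac\ell2]$, and satisfies $|g_2'(r)|\leq CR^H/(r-s)$. By Abel's inversion formula,
$$
g_2(r)=\int_s^rk(r-a)v(a)da,\qquad v(a):=c_H\int_s^a(a-r)^{-H-\frac12}g_2'(r)dr,
$$
for a suitable constant $c_H$. Put $\ell_j:=2^{j-1}\ell$, $t_j:=s+2\ell_j$ and $I_j:=[s+\ell_j,t_j]$, $j\geq0$. The function $v$ is supported in $\bigcup_jI_j$, and $|v|\leq C(1+j)R^H\ell_j^{-H-1/2}$ on $I_j$. Thus
\begin{equation}
\label{v}
\|v\|_{L^2(I_j)}\leq C(1+j)R^H\ell_j^{-H}.
\end{equation}
Adding $\tau g_2$ to $y$ has the same effect as adding $\tau\int v$ to $W$. Let $Y_t$ denote the state of $X^{s,y+\tau g_2}$, and put $\xi_j:=\int_{I_j}v\cdot dW$. By the Cameron--Martin formula,
$$
\frac d{d\tau}U_s(y+\tau g_2)=\E\Bigl[\Phi(X^{s,y+\tau g_2})\int_s^\infty v\cdot dW\Bigr]=\sum_{j\geq0}\E\bigl[\xi_j\,U_{t_j}(Y_{t_j})\bigr].
$$
Fix $j$. Replace the increments of $W$ on $I_j$ by those of an independent copy $W'$, and let $Y'_{t_j}$ and $\varphi'$ be the resulting state and drift part. The variable $\xi_j$ is centred and independent of $Y'_{t_j}$. Therefore
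$$
\bigl|\E[\xi_jU_{t_j}(Y_{t_j})]\bigr|\leq\|v\|_{L^2(I_j)}\,\bigl\|U_{t_j}(Y_{t_j})-U_{t_j}(Y'_{t_j})\bigr\|_{L^2(\mathbb P)} .
$$
We claim that the last factor is at most $C(K+1)\ell_j^{H\theta}$. For $\ell_j>1$ this is trivial. For $\ell_j\leq1$, write
$$
Y_{t_j}-Y'_{t_j}=G+(\varphi-\varphi')(\cdot\wedge t_j),\qquad G(r):=\int_{I_j}k(r-a)\,d(W-W')(a).
$$
By \eqref{mult}, it suffices to show that each of the two terms lies in $\Lambda\,\mathcal G(t_j,\ell_j)$ for a random $\Lambda$ with $\E\Lambda^2\leq C$. The second term vanishes before $I_j$ and is constant after $t_j$, so for it this follows from Lemma \ref{occ}$(\mathbf c)$ and \eqref{kh}. For $G$, rescale $I_j$ to $[0,1]$. On $[0,2]$, $G$ is a continuous Gaussian process, so its supremum has finite moments. For $r\geq2$, integration by parts gives
$$
|G(r)|+r|G'(r)|\leq Cr^{H-\frac12}\sup_{[0,1]}|W-W'| ,
$$
and $H<\frac12$. This proves the claim. Together with \eqref{v}, it yields
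$$
\Bigl|\frac d{d\tau}U_s(y+\tau g_2)\Bigr|\leq C(K+1)R^H\sum_{j\geq0}(1+j)\ell_j^{-H(1-\theta)}\leq C_1(K+1)R^H\ell^{-H(1-\theta)},
$$
which gives $(\mathbf b)$.

\smallskip

Choose $L$ so that $C_1L^{-H(1-\theta)}\leq\frac14$, and then $\kappa$ so that $(2\kappa L^H)^\theta\leq\frac14$. Neither choice depends on $T$. Adding $(\mathbf a)$ and $(\mathbf b)$, we find $K\leq\max\{2L^{H\theta},\,T+\frac14+\frac K2\}$. Since $K<\infty$, it follows that $K\leq C$.
\end{proof}

Now $\kappa$ is fixed. We set
$$
\delta:=\frac{\kappa}{2C_0\|\gamma\|_1}
$$
and let $|b|\in\M_\delta$. Then the fields $P_\sigma b$, $b^{(\eps)}$ and the fields $b^n$ of Theorem \ref{main}(\textit{ii}) are all regular.

\begin{lemma}
\label{stab}
Let $c$ be regular, with Lipschitz constant at most $\Lambda\in\mathbb N$. Let $X^c$ solve \eqref{sde} with drift $c$. Let $V$ be adapted and c\`adl\`ag, and let
$$
\hat X(t)=x-\int_0^tc(\hat X(r))dr+B^H(t)+V(t),\qquad 0\leq t<T .
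$$
Then $|\E\Phi(\hat X)-\E\Phi(X^c)|\leq C\Lambda^{1-\theta}(\E[V])^\theta$ for every test functional $\Phi$.
\end{lemma}

\begin{proof}
We may assume $\E[V]\leq1$. Put $t_j:=j/\Lambda$, $0\leq j\leq n:=\Lambda T$, and $V(0-):=0$. Let $y$ be the $\F_0$-measurable path in the representation \eqref{proc} of $X^c$. Let $\hat Y_j$ be the path that equals $\hat X$ on $[0,t_j[$ and equals
$$
y(r)+\int_0^{t_j}k(r-a)dW(a)-\int_0^{t_j}c(\hat X(a))da+V(t_j-)\qquad\text{for }r\geq t_j .
$$
Then $\E U_0(\hat Y_0)=\E\Phi(X^c)$ and $U_T(\hat Y_n)=\Phi(\hat X)$.

Restart the unperturbed equation at time $t_j$ from $\hat Y_j$, with the same $W$, and let $\tilde Y$ be its state at time $t_{j+1}$. The increments of $W$ after $t_j$ are independent of $\F_{t_j}$, so $\E U_{t_{j+1}}(\tilde Y)=\E U_{t_j}(\hat Y_j)$.

Let $V_j$ be the mass of $|dV|$ on $[t_j,t_{j+1}[$. The difference $\hat Y_{j+1}-\tilde Y$ vanishes before $t_j$. By Gronwall's inequality, it is bounded by $3V_j$ on $[t_j,t_{j+1}[$. From $t_{j+1}$ on, it is a constant of norm at most $4V_j$. By \eqref{past} and Lemma \ref{holder},
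$$
\bigl|\E U_{t_{j+1}}(\hat Y_{j+1})-\E U_{t_j}(\hat Y_j)\bigr|\leq3\,\E V_j+C\,\E V_j^\theta .
$$
Sum over $j$, and use $\sum_j\E V_j^\theta\leq n^{1-\theta}(\E[V])^\theta$.
\end{proof}

\begin{lemma}
\label{approx}
Let $X$ be an admissible weak solution of \eqref{sde}, and let $0<\eps\leq1$. There are adapted c\`adl\`ag processes $\hat X$, $V$ such that
$$
\hat X(t)=x-\int_0^tb^{(\eps)}(\hat X(r))dr+B^H(t)+V(t),\qquad 0\leq t<T,
$$
$$
\E[V]\leq C\eps^{\frac\eta2},\qquad \E\bigl(1\wedge\sup_{t<T}|\hat X(t)-X(t)|\bigr)\leq C\eps .
$$
\end{lemma}

\begin{proof}
Let $c:=P_\sigma b$ and $\zeta(t):=\varphi(t)+\int_0^tc(X(r))dr$. By \eqref{reg}, or by Lemma \ref{occ}$(\mathbf b)$ if $b$ is a function, $\sup_{[0,T]}|\zeta|\to0$ in probability as $\sigma\downarrow0$. Take $M,A,u$ from Lemma \ref{corr}. The bounds on them do not depend on $\sigma$.

Put $a:=\eps^{1+\eta/2}$. Let $\tau_0:=0$, and let $\tau_{i+1}$ be the first time after $\tau_i$ at which $|M-M(\tau_i)|=a$. Set $\bar M:=M(\tau_i)$ on $[\tau_i,\tau_{i+1}[$. Then $|M-\bar M|\leq a$. By optional stopping, the expected number of jumps of $\bar M$ before $T$ is at most $a^{-2}\E|M(T)|^2$. Hence $\E[\bar M]\leq C\eps^{\eta/2}$. Define
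$$
w:=M-\bar M-u,\qquad \hat X:=X+w-\zeta .
$$
Then $|w|\leq C\eps$, and
$$
\hat X(t)=x-\int_0^tc^{(\eps)}(X(r))dr+B^H(t)-\bar M(t)-A(t).
$$
So $\hat X$ satisfies the required equation with
$$
V(t):=\int_0^t\bigl(b^{(\eps)}(\hat X(r))-c^{(\eps)}(X(r))\bigr)dr-\bar M(t)-A(t).
$$
The field $b^{(\eps)}$ is bounded and Lipschitz, and $c^{(\eps)}=P_\sigma b^{(\eps)}$. Therefore, as $\sigma\downarrow0$,
$$
\E\int_0^T\bigl|b^{(\eps)}(\hat X)-b^{(\eps)}(X+w)\bigr|dr+\|b^{(\eps)}-c^{(\eps)}\|_\infty\to0 .
$$
Put $\mu:=|b|$. We have $|\nabla b^{(\eps)}|\leq C\eps^{-1}\mu_\eps$. By \eqref{loglip},
\begin{align*}
&\E\int_0^T\bigl|b^{(\eps)}(X+w)-b^{(\eps)}(X)\bigr|dr\leq C\eps^{-1}\E\int_0^T\mu_\eps(X)\,(a+|u|)\,dr\\
&\text{(Lemma \ref{occ}$(\mathbf a)$ for the first term; \eqref{E} with $\rho=\eps$ and Lemma \ref{corr} for the second)}\\
&\leq C\eps^{-1}\Bigl(a+\eps^{\frac{\eta-\alpha}2}\,\eps^{1+\frac{\alpha+\eta}2}\Bigr)\leq C\eps^{\frac\eta2}.
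\end{align*}
Both assertions follow on taking $\sigma$ small enough.
\end{proof}

It remains to assemble the four parts of the theorem.

\smallskip

\emph{Uniqueness in} (\textit{ii}). Given two admissible solutions, choose the initial rescaling so that $t_0=1$ serves for both. Let $X$ be either of them, and let $X^\eps$ solve \eqref{sde} with drift $b^{(\eps)}$. By \eqref{mu}, the Lipschitz constant of $b^{(\eps)}$ is at most $C\eps^{-1-\alpha}$. Lemmas \ref{stab} and \ref{approx}, together with \eqref{theta}, give
\begin{equation}
\label{rate}
|\E\Phi(X)-\E\Phi(X^\eps)|\leq C\eps+C\eps^{-(1+\alpha)(1-\theta)}\eps^{\frac{\theta\eta}2}\leq C\eps^{\frac\eta4}.
\end{equation}
The law of $X^\eps$ does not depend on the solution considered. Test functionals determine measures on $C([0,T],\R^d)$, since, up to constant factors, they include all bounded Lipschitz functions of finitely many integrals $\int_0^Tg_i\cdot X\,dr$ with bounded $g_i$. So the two laws coincide.

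\smallskip

\emph{Proof of} (\textit{i}) \emph{and of the convergence in} (\textit{ii}). Let $b^n$ be as in (\textit{ii}); one may take $b^n=P_{1/n}b$. The corresponding solutions $X^n=x+B^H+\varphi^n$ are admissible by Lemma \ref{occ}$(\mathbf c)$. By \eqref{kh} and Kolmogorov's criterion, the laws of $(W,B^H,\varphi^n)$ are tight. Let $(W,B^H,\varphi)$ be a limit point, and put $X:=x+B^H+\varphi$.

The increments of $W$ after $t$ are independent of the past of $(W,\varphi)$. Variation is lower semicontinuous under uniform convergence. Testing against nonnegative bounded continuous functionals of the past, we thus obtain \eqref{adm} for $\varphi$ in the filtration generated by $(W,\varphi)$. By continuity of paths, both properties persist after the usual augmentation. So $X$ is admissible.

The fields $(b^n)^{(\eps)}$ are uniformly bounded and Lipschitz, and they converge locally uniformly to $b^{(\eps)}$. Apply \eqref{sup} to $X^n$ with $c=b^n$, and pass to the limit:
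$$
\E\sup_{t\leq T}\Bigl|\varphi(t)+\int_0^tb^{(\eps)}(X(r))dr\Bigr|\leq C\eps^{\frac\eta2}.
$$
Next apply \eqref{sup} to $X$ with $c=P_\sigma b$, and let $\sigma\downarrow0$ and then $\eps\downarrow0$. This gives \eqref{reg}. If $b$ is a function, Lemma \ref{occ}$(\mathbf a)$, $(\mathbf b)$ show that $\varphi=-\int_0^\cdot b(X(r))dr$. Thus every limit point is an admissible solution. By uniqueness, the whole sequence converges.

\smallskip

\emph{Proof of} (\textit{iii}). Here the constants also depend on $b$. Let $\tau_n$ be the first time at which $[\varphi]_{0,t}=n$. Put $\varphi_n:=\varphi(\cdot\wedge\tau_n)$ and $X_n:=x+B^H+\varphi_n$. Let $f$ be $|P_\sigma b|$ if $b$ is a measure, and $|b|\wedge\sigma^{-1}$ if $b$ is a function. By \eqref{sub} and \eqref{ptw}, for $r\leq1$ and uniformly in $\sigma$,
$$
P_rf\leq Cr^{-H\alpha'},\qquad |\nabla P_rf|\leq Cr^{-H-H\alpha'} .
$$
Put $\nu:=1-H-H\alpha'=H(\alpha-\alpha')>0$. By \eqref{duh}, for $t-s\leq1$,
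$$
\E_s\int_s^tf(X_n(r))dr\leq C(t-s)^{H+\nu}+C(t-s)^\nu\,\E_s[\varphi_n]_{s,t}.
$$
Along a suitable sequence $\sigma\downarrow0$ we have $[\varphi_n]_{s,t}\leq\liminf\int_s^tf(X_n(r))dr$ a.s. By Fatou's lemma, the left-hand side above may be replaced by $\E_s[\varphi_n]_{s,t}$, which is at most $n$. For small $t-s$ we absorb the last term, and then let $n\to\infty$. This gives $\E_s[\varphi]_{s,t}\leq2C(t-s)^{H+\nu}$, and so \eqref{adm} holds for small $t_0$.

\smallskip

\emph{Proof of} (\textit{iv}). Take $\hat X$ and $V$ from Lemma \ref{approx}. Let $X^+$ solve the same equation as $\hat X$, with $V$ replaced by $|V(0)|+[V]_{0,\cdot}$. Each of the differences $X^+-\hat X$ and $X^+-X^\eps$ solves a linear equation with a bounded coefficient and a nonnegative nondecreasing forcing term. Hence $X^+\geq\hat X\vee X^\eps$, and
$$
|\tanh\hat X-\tanh X^\eps|\leq2\tanh X^+-\tanh\hat X-\tanh X^\eps .
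$$
Apply Lemma \ref{stab} to $X^+$ and to $\hat X$, with $\Phi(y):=T^{-1}\int_0^T\tanh y(r)dr$. As in \eqref{rate}, we get
$$
\E\int_0^T|\tanh X(r)-\tanh X^\eps(r)|dr\leq C\eps^{\frac\eta4}.
$$
So $X^\eps\to X$ in $dt\otimes\mathbb P$-measure. Each $X^\eps$ is a fixed non-anticipating functional of $B^H$, and $X$ is continuous. Both assertions of (\textit{iv}) follow. \qed

\section*{Appendix: Proof of Lemma A}

Fix $0<r\leq1$ and $z\in\R^d$. For $0<\ell\leq r$ put
$$
q(\ell):=\Gamma_{\ell^H}\bigl(Y_{r-\ell}(r)-z\bigr).
$$
The process $t\mapsto\int_{r-\ell}^tk(r-s)dW(s)$, $t\in[r-\ell,r]$, is a deterministic time change of a Brownian motion, with total variance $\ell^{2H}$. This, together with \eqref{kh} and $\kappa\leq\frac18$, gives
\begin{equation}
\label{star}
\tag{$\star$}
\E_{r-\ell}\exp\Bigl(2\ell^{-H}\sup_{r-\ell\leq t\leq r}|Y_t(r)-Y_{r-\ell}(r)|\Bigr)\leq C .
\end{equation}

Let $\lambda\geq4$, $\kappa\leq\lambda^{-d-1}$ and $\ell':=\lambda^{1/H}\ell\leq r$. We first show that
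\begin{equation}
\label{2star}
\tag{$\star\star$}
\E_{r-\ell'}\,q(\ell)\leq C_2\,q(\ell'),
\end{equation}
where $C_2$ depends only on $d$. Measure lengths in units of $\ell^H$, and write
$$
Y_{r-\ell}(r)-z=a+\xi+D,\qquad a:=Y_{r-\ell'}(r)-z .
$$
Here $\xi$ is centred Gaussian with covariance $(\lambda^2-1)I$ and is independent of $\F_{r-\ell'}$, while $D$ is the increment of $\varphi$. With all expectations conditional on $\F_{r-\ell'}$,
$$
\E e^{-|a+\xi+D|}\leq\E e^{-|a+\xi|}+\bigl(\E e^{-2|a+\xi|}\bigr)^{\frac12}\bigl(\E(e^{|D|}-1)^2\bigr)^{\frac12}.
$$
The density of $\xi$ is at most $C\Gamma_\lambda$, so the first term is at most $C\lambda^{-d}e^{-|a|/\lambda}$. Since $e^{-|a+\xi|}\leq e^{-|a|/\lambda}e^{|\xi|/\lambda}$, the first factor of the second term is at most $Ce^{-|a|/\lambda}$. By \eqref{kh}, and since $\kappa\lambda\leq\lambda^{-d}\leq\frac14$,
$$
\E(e^{|D|}-1)^2\leq\sum_{n\geq2}(2\kappa\lambda)^n\leq8\lambda^{-2d}.
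$$
This proves \eqref{2star}.

Now fix $\lambda\geq4$ with $\lambda^\eta\geq C_2$, and require $\kappa\leq\lambda^{-d-1}$. Put $R:=r^H$, and let $n$ be the largest integer such that $\ell'':=\lambda^{n/H}\ell\leq r$. Applying \eqref{2star} $n$ times, we get $\E_0q(\ell)\leq(R/\rho)^\eta\,\E_0q(\ell'')$. Moreover,
$$
q(\ell'')\leq\lambda^d\,\Gamma_R(y(r)-z)\exp\bigl(R^{-1}|Y_{r-\ell''}(r)-y(r)|\bigr).
$$
By \eqref{star} with $\ell=r$, it follows that
$$
\E_0q(\ell)\leq C(R/\rho)^\eta\,\Gamma_R(y(r)-z).
$$
Multiply by $\mu_\rho(z)^2$ and integrate in $z$. Using \eqref{loglip} and then \eqref{mu}, we obtain
$$
\E_0\,\mu_\rho\bigl(Y_{r-\ell}(r)\bigr)^2\leq C\Bigl(\frac R\rho\Bigr)^\eta(\Gamma_R*\mu_\rho^2)(y(r))\leq C\delta^2R^{-\alpha-\eta}\rho^{\eta-\alpha}.
$$
By \eqref{loglip} and \eqref{star}, the same bound holds for $\E_0S_\ell(r)^2$ whenever $\ell\leq r\leq1$. The function $R^{-\alpha-\eta}=r^{H(1-\eta)-1}$ is integrable on $[0,1]$. For $r<\ell$ we use $S_\ell(r)\leq C\delta\rho^{-\alpha}$, which contributes at most
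$$
C\delta^2\ell\rho^{-2\alpha}=C\delta^2\rho^{1-\alpha}\leq C\delta^2\rho^{\eta-\alpha}.
$$
Adding the two contributions gives \eqref{E}. \qed

\begin{thebibliography}{BLMa}

\bibitem[ART]{ART} L.\,Anzeletti, A.\,Richard and E.\,Tanr\'e, Regularisation by fractional noise for one-dimensional differential equations with distributional drift, \emph{Electron. J. Probab.} \textbf{28} (2023).

\bibitem[BLMa]{BLMa} O.\,Butkovsky, K.\,L\^e and T.\,Matsuda, Strong well-posedness and path-by-path uniqueness for fractional SDEs with integrable drifts, arXiv:2611.16344.

\bibitem[BLMy]{BLMy} O.\,Butkovsky, K.\,L\^e and L.\,Mytnik, Stochastic equations with singular drift driven by fractional Brownian motion, arXiv:2302.11937.

\bibitem[BM]{BM} O.\,Butkovsky and L.\,Mytnik, Weak uniqueness for singular stochastic equations, arXiv:2405.13780.

\bibitem[CG]{CG} R.\,Catellier and M.\,Gubinelli, Averaging along irregular curves and regularisation of ODEs, \emph{Stochastic Process. Appl.} \textbf{126} (2016).

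\bibitem[FGP]{FGP} F.\,Flandoli, M.\,Gubinelli and E.\,Priola, Well-posedness of the transport equation by stochastic perturbation, \emph{Invent. Math.} \textbf{180} (2010).

\bibitem[GG]{GG} L.\,Galeati and M.\,Gerencs\'er, Solution theory of fractional SDEs in complete subcritical regimes, \emph{Forum Math. Sigma} \textbf{13} (2025).

\bibitem[H]{H} M.\,Hairer, Ergodicity of stochastic differential equations driven by fractional Brownian motion, \emph{Ann. Probab.} \textbf{33} (2005).

\bibitem[HR]{HR} E.\,Hess-Childs and K.\,Rowan, Sharp pathwise nonuniqueness for additive SDEs, arXiv:2604.23883.

\bibitem[Ki]{Ki} D.\,Kinzebulatov, A new approach to the $L^p$-theory of $-\Delta+b\cdot\nabla$, and its applications to Feller processes with general drifts, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} \textbf{17} (2017).

\bibitem[KS]{KS} D.\,Kinzebulatov and Yu.\,A.\,Semenov, Brownian motion with general drift, \emph{Stochastic Process. Appl.} \textbf{130} (2020).

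\bibitem[KY]{KY} D.\,Kinzebulatov and C.\,Yue, Non-local SDEs, critical drifts and local blow-ups, arXiv:2606.02786.

\bibitem[Kr]{Kr} N.\,V.\,Krylov, On weak and strong solutions of time inhomogeneous It\^o's equations with VMO diffusion and Morrey drift, arXiv:2303.11238.

\bibitem[L]{L} K.\,L\^e, A stochastic sewing lemma and applications, \emph{Electron. J. Probab.} \textbf{25} (2020).

\bibitem[NO]{NO} D.\,Nualart and Y.\,Ouknine, Regularization of differential equations by fractional noise, \emph{Stochastic Process. Appl.} \textbf{102} (2002).

\bibitem[VZ]{VZ} F.\,Viens and J.\,Zhang, A martingale approach for fractional Brownian motions and related path dependent PDEs, \emph{Ann. Appl. Probab.} \textbf{29} (2019).

\end{thebibliography}

\end{document}
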